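\documentclass[10pt]{amsart}

\usepackage{amsmath, amsfonts, amsthm, amssymb, fullpage, enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}

\begin{document}
\title{S\'ark\"ozy's Theorem for Odd Powers\\ up to the Diophantine Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for odd $k$, estimates for Weyl sums pass with no loss in the exponent to upper bounds for subsets of $\{1,2,\dots,N\}$ with no $k$th power differences. A set with no cube differences has $O(N^{11/12+\epsilon})$ elements, and any further power saving would improve the classical bound for the fractional parts of $\alpha n^3$. Assuming square-root cancellation in Weyl sums, we show that the saving in Ruzsa's construction is asymptotically optimal as $k\to\infty$ with $k$ odd and $2k+1$ prime.
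\end{abstract}
\maketitle
\setlength{\parskip}{5pt}

\section{Introduction}
\subsection{Background and previous results}
Let $D_k(N)$ be the size of the largest $A\subseteq[1,N]=\{1,\dots,N\}$ such that $n^k\notin A-A$ for all $n\in\N$. Furstenberg \cite{Furst} and S\'ark\"ozy \cite{Sark} proved that $D_2(N)=o(N)$. For many years the strongest quantitative results came from the method of Pintz, Steiger, and Szemer\'edi \cite{PSS}, which was carried over to all powers in \cite{BPPS} and then to quadratic polynomials. Recall that a polynomial is \emph{intersective} if it has a root to every modulus.

\begin{thmA}[Hamel, Lyall, and Rice, \cite{HLR}]
Let $h\in\Z[x]$ be an intersective quadratic and let $\rho<1/\log 3$. If no nonzero value $h(n)$, $n\in\N$, is a difference of two elements of $A\subseteq[1,N]$, then
\[ |A|\ll N(\log N)^{-\rho\log\log\log\log N}. \]
\end{thmA}

Bloom and Maynard \cite{BM} removed one logarithm from the exponent for squares. Green and Sawhney \cite{GS} then reached $D_2(N)\ll N\exp(-c\sqrt{\log N})$, and their method was extended to intersective polynomials in \cite{Adajar}. Power savings were announced in two recent preprints.

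\begin{thmB}[OpenAI, \cite{OAI1,OAI2}]
For each $k\geq2$ there is $c_k>0$ with $D_k(N)\ll N^{1-c_k}$. The same bound holds with $n^k$ replaced by any intersective polynomial of degree $k$.
\end{thmB}

The question that remains is the size of the exponent. Ruzsa \cite{Ruzsa} gave digit constructions which show, for instance, that
\begin{equation}\label{ruzsa}
D_k(N)\gg N^{1-\frac{\log(2+1/k)}{k\log(2k+1)}}\qquad\text{when $2k+1$ is prime.}
\end{equation}
The records are $D_3(N)\gg N^{0.8616}$, due to Lewko \cite{Lewko}, and $D_2(N)\gg N^{0.7527}$, due to Krachun \cite{Krachun}. In contrast, the value of $c_3$ in \cite{OAI2} is less than $(1201!)^{-48001}$, as computed in \cite{FLMMR}. For cubes a much better exponent has been obtained by the van der Corput method.

\begin{thmC}[Fan, Lott, Magyar, Matolcsi, and Ruzsa, \cite{FLMMR}]
For every $\epsilon>0$ we have $D_3(N)\ll N^{59/60+\epsilon}$.
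\end{thmC}

There is a Diophantine limit to what any method can currently be expected to give. By considering Bohr sets, one sees that a bound $D_k(N)\ll N^{1-\theta/k}$ implies
\begin{equation}\label{heil}
\min_{1\leq n\leq X}\|\alpha n^k\|\ll X^{-\theta}\qquad\text{for all }\alpha\in\R,
\end{equation}
where $\|\cdot\|$ is the distance to the nearest integer. This is Heilbronn's problem. The estimate (\ref{heil}) is known for all $\theta$ less than
\begin{equation}\label{tauk}
\tau_k=\max\Big\{2^{1-k},\ \frac1{k(k-1)}\Big\},
\end{equation}
by work of Danicic (see \cite{BakerBook}) and Baker \cite{Baker}. For large $k$, Wooley \cite{Wooley} proved it with $1/\theta=k(\log k+O(\log\log k))$. To our knowledge Danicic's exponent $1/4$ for cubes, which dates from the 1950s, has never been improved.

\subsection{Main results of this paper}
For odd powers we reach this limit. That is, arbitrary sets obey the bounds just quoted for one-dimensional Bohr sets.

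\begin{theorem}\label{main}
If $k\geq3$ is odd and $\epsilon>0$, then
\[ D_k(N)\ll_{k,\epsilon} N^{1-\tau_k/k+\epsilon}. \]
In particular, $D_3(N)\ll_\epsilon N^{11/12+\epsilon}$. Moreover, there is an absolute constant $C$ such that for all large odd $k$,
\[ D_k(N)\ll_k N^{1-\frac{1}{k^2(\log k+C\log\log k)}}. \]
\end{theorem}

Theorem \ref{main} is deduced from a transference theorem, Theorem \ref{transfer} below, which takes an estimate for Weyl sums as its input. When given the estimate that is expected to be true, it returns the correct answer asymptotically.

\begin{theorem}\label{sharp}
Assume that Weyl sums of odd degree have square-root cancellation in the sense of \textup{(\ref{sqrt})} below. Then, as $k\to\infty$ through odd integers,
\[ D_k(N)\ll_k N^{1-\frac{\log2-o(1)}{k\log k}}. \]
By \textup{(\ref{ruzsa})}, the constant $\log 2$ is best possible, and it is attained along the odd $k$ for which $2k+1$ is prime.
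\end{theorem}

Theorem \ref{main} also has an unconditional consequence for simultaneous approximation.

\begin{corollary}\label{simul}
Let $k\geq 3$ be odd, and let $0<\theta<\tau_k$ \textup{(}or, for large $k$, let $1/\theta=k(\log k+C\log\log k)$\textup{)}. There is $C_0=C_0(k,\theta)$ with the following property. If $d,X\in\N$, $\alpha_1,\dots,\alpha_d\in\R$, and $\delta_1,\dots,\delta_d\in(0,1]$ satisfy $\delta_1\cdots\delta_d\geq C_0X^{-\theta}$, then some $n\in[1,X]$ has $\|\alpha_in^k\|<\delta_i$ for every $i$.
\end{corollary}

\begin{proof}
As $s$ ranges over $[0,1)^d$, the set of $x\in[1,X^k]$ with fractional parts $\{\alpha_ix+s_i\}<\delta_i$ for all $i$ has average size $\delta_1\cdots\delta_dX^k$. By Theorem \ref{main} this exceeds $D_k(X^k)$ if $C_0$ is large. So one of these sets contains two elements differing by some $n^k$, and this $n$ has the required property.
\end{proof}

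Thus $\max_i\|\alpha_in^k\|\ll X^{-\theta/d}$ for some $n\leq X$, with the one-dimensional value of $\theta$ and with a constant independent of $d$. An exponent of order $1/d$ was first obtained by Maynard \cite{Maynard}, for general polynomials, and Lau \cite{Lau} showed that one can take $1/\theta$ to be about $10.5\,k(k-1)$ in that setting.

\subsection{Remark on even powers}
Our argument needs the complete exponential sums attached to $n^k$ to be real. It gives nothing for even $k$, and in particular it does not improve Theorem B for squares. We also stress that Theorem \ref{sharp} is conditional. Unconditionally, the savings in Theorem \ref{main} and in (\ref{ruzsa}) differ by a factor of order $k$.

\section{Preliminary Notation: Heights, Weyl Sums, and Local Exponents}
Fix an odd integer $k\geq3$. We write $e(x)=e^{2\pi ix}$ and $\T=\R/\Z$, and fractions are always in lowest terms unless they are written as sums. Let $t(q)$ be the least $t\in\N$ with $q\mid t^k$, and let $w$ be the multiplicative function given for $j\geq0$ by
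\[ w(p^{jk+1})=p^{j+1/2},\qquad w(p^{jk+i})=p^{j+1}\quad(2\leq i\leq k). \]
Both $t$ and $w$ are nondecreasing with respect to divisibility. By checking on prime powers, one finds that
\begin{equation}\label{wt}
\max\{q^{1/k},t(q)^{1/2}\}\leq w(q)\leq q^{1/2},
\end{equation}
and that if $q'=q/(q,n^k)$, then
\begin{equation}\label{dil}
t(q')=\frac{t(q)}{(t(q),n)}\quad\text{and}\quad w(q)\leq(t(q),n)\,w(q').
\end{equation}

\begin{definition}
The \emph{height} of $\alpha\in\T$ at scale $X$ is
\[ H_X(\alpha)=\min_{a/q}\ w(q)\big(1+X^k\|\alpha-a/q\|\big)^{1/k}. \]
\end{definition}

The usual major arc approximation to $\sum_{n\leq X}e(\alpha n^k)$ is $O(X^{1+\epsilon}/H_X(\alpha))$. By square-root cancellation we mean the conjectural estimate
\begin{equation}\label{sqrt}
\sum_{n\leq X}e(\alpha n^k)\ll_{k,\epsilon} X^{1+\epsilon}H_X(\alpha)^{-1}+X^{1/2+\epsilon}\qquad(\alpha\in\T).
\end{equation}
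We will need much less.

\begin{definition}
A number $\tau\in(0,1/4]$ is \emph{admissible} if for each $\epsilon>0$ there are sets $\mathcal S(X)\subseteq[1,X]$, defined for all large real $X$, such that $|\mathcal S(X)|\gg_\epsilon X$ and
\[ \sum_{m\in\mathcal S(X)}e(\alpha m^k)\ll_\epsilon X^{1+\epsilon}\big(H_X(\alpha)^{-4\tau}+X^{-\tau}\big)\qquad(\alpha\in\T). \]
\end{definition}

\begin{proposition}\label{adm}
The number $\tau_k$ is admissible. There is an absolute constant $C$ such that $1/(k(\log k+C\log\log k))$ is admissible for all large $k$.
\end{proposition}

Next we quantify the local obstructions. If $\xi\in\Q/\Z$ has denominator $p^e$ with $e\geq1$, let $U(\xi)$ be the average of $e(\xi n^k)$ over the units $n$ modulo $p^e$. This is real because $k$ is odd. Let $u_p$ be the supremum of $|U(\xi)|$ over all such $\xi$, and put
\[ \gamma_p=\frac{u_p}{1+u_p},\qquad \Gamma(t)=\prod_{p^j\| t}\gamma_p^{\,j},\qquad \lambda_k=\inf_p\frac{\log(1/\gamma_p)}{\log p}. \]

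\begin{proposition}\label{local}
We have $U(\xi)=0$ if $e>k$, and
\[ 1/p\leq\gamma_p\leq\min\{1/2,\ p^{-1/k},\ kp^{-1/2}\}. \]
In particular $\lambda_k\geq1/k$. As $k\to\infty$, we have $\lambda_k\geq(\log2-o(1))/\log k$.
\end{proposition}

These two propositions are applications of known estimates, and we prove them in the appendices. We can now state the transference theorem.

\begin{theorem}\label{transfer}
If $\tau$ is admissible and $0<\theta<\min\{\tau,\lambda_k\}$, then $D_k(N)\ll N^{1-\theta/k}$.
\end{theorem}

The exponents in Proposition \ref{adm} are at most $1/k$, so Theorem \ref{main} follows, after increasing $C$. If (\ref{sqrt}) holds, then $1/4$ is admissible, and Theorem \ref{sharp} follows from the last assertion of Proposition \ref{local}. In fact Theorem \ref{sharp} only needs $1/\log k$ to be admissible.

\noindent\textbf{Remark on notation.} From now on $X=N^{1/k}$ and $\sigma=\theta/k$. For $f$ supported on $[1,N]$ and $\mathfrak A\subseteq\T$, we set
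\[ \widehat f(\alpha)=\frac1N\sum_xf(x)e(-x\alpha),\qquad \mathcal E(\mathfrak A)=N\int_{\mathfrak A}|\widehat f(\alpha)|^2\,d\alpha. \]
Implied constants may depend on all fixed parameters. The number $\epsilon>0$ is arbitrarily small and may change from line to line.

\section{Overview of the argument}
Suppose $A\subseteq[1,N]$ has no $k$th power differences, and let $f=(N/|A|)1_A$. Then
\begin{equation}\label{zero}
\int_\T|\widehat f(\alpha)|^2W(\alpha)\,d\alpha=0\qquad\text{for every }W(\alpha)=\sum_{n\geq1}a_n\cos(2\pi n^k\alpha)\text{ with finitely many terms}.
\end{equation}
The van der Corput method looks for such a $W$ with $W(0)\approx1$ and with negative part everywhere smaller than the density of $A$. To arrange this at all rationals of moderate denominator, the coefficients $a_n$ must involve congruence conditions to moduli as large as a fixed power of $N$. Those conditions weaken the minor arc estimates, and this is the source of the loss in Theorem C.

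We use only moduli up to $R=N^{c}$ with $c$ arbitrarily small. The minor arcs then suffer no loss, but $W$ can be as negative as a small power of $1/R$, which is far larger than the density of $A$. To compensate, we show that $|\widehat f|^2$ has little mass where this happens. There are two parts.

\begin{quotation}
\noindent\textbf{Part 1} (The Level Inequality): If $A$ is extremal, then its density cannot increase much on any progression whose step is a $k$th power. We deduce that the \emph{total} mass of $|\widehat f|^2$ on frequencies of height at most $Z$ is $O(N^\epsilon Z^{4\theta})$. The proof bounds this mass through a high moment, and bounds the moment by the same kind of mass on subprogressions. The resulting inequality closes on itself.
\medskip

\noindent\textbf{Part 2} (The Cosine Polynomial): We build $W$ on products $mn$. The long variable $m$ carries the Weyl sum estimate. The short variable $n$ carries weights which make $W$ essentially nonnegative near every $a/q$ with $t(q)\leq R$.
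\end{quotation}

Several ingredients come from earlier work. The weights on $n$ are those of \cite{FLMMR}, which realize the modular construction of Matolcsi and Ruzsa \cite{MR}. Passing to an extremal set is the inductive form of the density increment argument, as in \cite{GS,OAI1,LMP}. The use of high moments of sums over rationals goes back to \cite{PSS} and \cite{BM}. Controlling such moments by restrictions is the idea behind global hypercontractivity \cite{KLLM} and the arithmetic level-$d$ inequality \cite{GS}. What is needed here, and supplied by Lemma \ref{discrete}, is a version for polynomially small densities with exponents good enough to reach $\theta=1/4$.

\section{Reduction of Theorem \ref{transfer} to Two Lemmas}

\begin{definition}
Let $M\geq1$. A function $g:\Z\to\C$ is \emph{$M$-spread} if it is supported in a real interval of length $M$ and
\[ \sum_{x\in P}|g(x)|\leq M^\sigma|P|^{1-\sigma} \]
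for every finite arithmetic progression $P$ whose step is a $k$th power. In particular $|g|\leq M^\sigma$.
\end{definition}

\subsection{Two Key Lemmas}
The first lemma carries out Part 1 and the second carries out Part 2.

\begin{lemma}\label{level}
Let $0<\theta<1/4$, and let $f$ be $N$-spread and supported on $[1,N]$.
\begin{enumerate}[\upshape(i)]
\item For every $Z\geq1$ we have $\mathcal E(\{\alpha:H_X(\alpha)\leq Z\})\ll N^\epsilon Z^{4\theta}$.
\item Fix $\ell\in\N$. Let $s\in\N$ and $T,V\geq1$ satisfy $(sT)^{2k\ell}\leq N/2V$. Let $\mathfrak A(s,T,V)$ be the set of all
\[ \frac b{s^k}+\frac aq+\beta\qquad\text{with}\quad b\in\Z,\quad(q,s)=1,\quad t(q)\leq T,\quad|\beta|\leq V/N. \]
Then $\mathcal E(\mathfrak A(s,T,V))\ll N^\epsilon V^{2\sigma}(sT^2)^{\theta(1+2/\ell)}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{cosine}
Let $\tau$ be admissible, let $\epsilon>0$, and let $2\leq R\leq Z\leq X^{1/100k}$ with $Z$ large. Put $Y=Z^{3k}$. There is a cosine polynomial $W$ as in \textup{(\ref{zero})} with the following properties.
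\begin{enumerate}[\upshape(i)]
\item For all $\alpha$, we have $|W(\alpha)|\ll N^\epsilon R^2\big(H_X(\alpha)^{-4\tau}+(X/Y)^{-\tau}\big)$.
\item If $\alpha=a/q+\beta$ and $w(q)(1+N|\beta|)^{1/k}\leq Z$, then
\[ \max\{-W(\alpha),0\}\ll N^\epsilon\,1_{t(q)>R}\,\Gamma(t(q))\,(1+N|\beta|)^{-1/k}+Z^{-3}. \]
\item If $|\alpha|\leq1/10N$, then $W(\alpha)\geq1/2$.
\end{enumerate}
\end{lemma}

\subsection{Proof that Lemmas \ref{level} and \ref{cosine} imply Theorem \ref{transfer}}
Suppose that $D_k(N)/N^{1-\sigma}$ is unbounded. Then there are arbitrarily large $N$ at which this ratio is at least as large as at every smaller integer. Take such an $N$, let $A\subseteq[1,N]$ be a set of size $D_k(N)$ with no $k$th power differences, and let $f=(N/|A|)1_A$. If $P\subseteq[1,N]$ is a progression whose step is a $k$th power, then rescaling shows that
\[ |A\cap P|\leq D_k(|P|)\leq|A|(|P|/N)^{1-\sigma}. \]
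Hence $f$ is $N$-spread.

We now choose the parameters. Fix $\theta'$ with $\theta<\theta'<\min\{\tau,\lambda_k\}$, and fix $\ell$ so large that $\theta''=\theta(1+2/\ell)<\theta'$. Since $2\theta'<1/2$, Proposition \ref{local} gives $p_0$ such that
\begin{equation}\label{gammas}
\gamma_p\leq p^{-\theta'}\ \text{ for all }p,\qquad\gamma_p\leq p^{-2\theta'}\ \text{ for }p\geq p_0.
\end{equation}
Let $Z=X^\eta$ and $R=Z^{\tau-\theta}$, where $\eta>0$ is small in terms of $k$, $\ell$ and $\tau-\theta$. Finally, let $\epsilon$ be small in terms of all of these, and let $W$ be given by Lemma \ref{cosine}.

If $|\alpha|\leq1/10N$, then $|\widehat f(\alpha)|\geq1/2$, because $f\geq0$ and $\widehat f(0)=1$. By Lemma \ref{cosine}(iii), these $\alpha$ contribute at least $1/40$ to $N\int|\widehat f|^2W$. To contradict (\ref{zero}), it is therefore enough to show that
\begin{equation}\label{goal}
N\int_\T|\widehat f(\alpha)|^2\max\{-W(\alpha),0\}\,d\alpha=o(1).
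\end{equation}

First consider the $\alpha$ with $H_X(\alpha)>Z$. Plancherel's identity gives $\mathcal E(\T)\leq N^\sigma=X^\theta$. Dividing the heights into dyadic ranges and applying Lemmas \ref{level}(i) and \ref{cosine}(i), we find that these $\alpha$ contribute
\[ \ll N^\epsilon R^2\big(Z^{-4(\tau-\theta)}+Y^\tau X^{\theta-\tau}\big). \]
The first term is $N^\epsilon R^{-2}$, and the second is $o(1)$ because $\eta$ is small.

Now suppose $H_X(\alpha)\leq Z$, and write $\alpha=a/q+\beta$ as in Lemma \ref{cosine}(ii). The term $Z^{-3}$ there contributes $O(N^\epsilon Z^{-2})$, by Lemma \ref{level}(i). For the other term we may assume $t(q)>R$. Let $s$ be the largest divisor of $t(q)$ composed of primes less than $p_0$, and let $T$ and $V$ be the powers of two with
\[ T/2<t(q)/s\leq T,\qquad V/2\leq1+N|\beta|<V. \]
Then $\alpha\in\mathfrak A(s,T,V)$. By (\ref{wt}) we have $R<sT\leq2Z^2$ and $V\leq2Z^k$. So there are $O(N^\epsilon)$ possible triples $(s,T,V)$, and each satisfies the hypothesis of Lemma \ref{level}(ii). By (\ref{gammas}) we have $\Gamma(t(q))\ll(sT^2)^{-\theta'}$. Since $2\sigma<1/k$, each triple contributes
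\[ \ll N^\epsilon(sT^2)^{\theta''-\theta'}V^{2\sigma-1/k}\leq N^\epsilon R^{\theta''-\theta'}. \]
This proves (\ref{goal}), and the theorem follows.\qed

\section{The Level Inequality: Proof of Lemma \ref{level}}
We first prove an estimate at the rationals themselves. Fix $\ell\in\N$ and put $\rho=2\sigma(1+1/\ell)$. Let $\Psi$ be a multiplicative function, nondecreasing with respect to divisibility, such that
\begin{equation}\label{Psi}
\Psi(q)\geq\max\{t(q)^{2\theta},q^\rho\}.
\end{equation}
For $u\in\N$ and $y\geq1$, let $\mathcal Q(u,y)$ be the set of $\xi\in\Q/\Z$ whose denominator $q$ satisfies $(q,u)=1$ and $\Psi(q)\leq y$.

\begin{lemma}\label{discrete}
If $g$ is $M$-spread and
\begin{equation}\label{range}
\Psi(u)\,y\leq M^{\rho/2\ell},
\end{equation}
then
\[ \sum_{b=1}^u\ \sum_{\xi\in\mathcal Q(u,y)}\Big|\frac1M\sum_xg(x)e\big(-x(b/u+\xi)\big)\Big|^2\ll M^\epsilon u^{\sigma/2\ell}\,\Psi(u)^{1/2}\,y. \]
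\end{lemma}

\subsection{Proof of Lemma \ref{discrete}}
For a residue class $r$ modulo $u$, define
\[ \widehat g_{u,r}(\xi)=\frac uM\sum_{x\equiv r\,(u)}g(x)e(-x\xi),\qquad \delta(u,r)=\frac uM\sum_{x\equiv r\,(u)}|g(x)|,\qquad E(u,r,y)=\sum_{\xi\in\mathcal Q(u,y)}|\widehat g_{u,r}(\xi)|^2. \]
By orthogonality modulo $u$, the sum in the lemma is the average of $E(u,r,y)$ over $r$. Let $B$ be the least number such that
\begin{equation}\label{B}
E(u,r,y)\leq B\,\Psi(u)\,y
\end{equation}
for all triples $(u,r,y)$ with $y\geq1$ that satisfy (\ref{range}). It is finite, and our main task is to show that $B\ll M^\epsilon$.

Fix such a triple and put $Q=y^{1/\rho}$. By (\ref{Psi}) and (\ref{range}), all denominators in $\mathcal Q(u,y)$ are at most $Q$, and $uQ\leq M^{1/2\ell}$. We note that
\begin{equation}\label{mass}
\delta(u,r)\leq2\,t(u)^\theta.
\end{equation}
Indeed, write $t=t(u)$. If $t^k\leq M$, then the class $r$ splits into $t^k/u$ progressions of step $t^k$, each with at most $2M/t^k$ terms in the supporting interval, and we apply spreadness to each. If $t^k>M$, we use $|g|\leq M^\sigma\leq t^\theta$.

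Fix an integer $m_0\geq\max\{\ell,1/\epsilon\}$, and let $m\leq m_0$ be the largest integer with $Q^{2m}\leq M/u$. Then $m\geq\ell$. Either $m=m_0$ or $M/u<Q^{2m+2}$, so in both cases
\begin{equation}\label{choice}
(M/u)^{\sigma/2m}\leq M^\epsilon y^{1/2}.
\end{equation}
Let $G_q(x)$ be the sum of $\widehat g_{u,r}(\xi)e(x\xi)$ over the $\xi\in\mathcal Q(u,y)$ with denominator $q$, and put
\[ G=\sum_qG_q,\qquad S=\Big(\sum_q|G_q|^2\Big)^{1/2}. \]
These functions are periodic. We write $\E$ for the mean over a common period, and $\|\cdot\|_{2m}$ for the corresponding norm.

\noindent\textbf{Step 1: Passing to a moment.} Let $I$ be an interval of length $M$ supporting $g$. By H\"older's inequality and the bound $|g|\leq M^\sigma$,
\[ E(u,r,y)=\frac uM\sum_{x\equiv r\,(u)}g(x)\overline{G(x)}\leq\delta(u,r)^{1-1/2m}M^{\sigma/2m}\Big(\frac uM\sum_{\substack{x\in I\\x\equiv r\,(u)}}|G(x)|^{2m}\Big)^{1/2m}. \]
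Write $x=r+un$, so that $n$ lies in an interval of length $L=M/u$, with midpoint $n_0$ say. As a function of $n$, $|G|^{2m}$ is a trigonometric polynomial. Its frequencies have denominators at most $Q^{2m}\leq L$, and its constant term is $\E|G|^{2m}$, because $u$ is coprime to these denominators. Let $J(z)=(\sin\pi z/\pi z)^2$, and majorize the interval by a constant multiple of $J((n-n_0)/L)$. The Fourier transform of $J$ vanishes outside $(-1,1)$, so by Poisson summation every nonzero frequency contributes zero. With (\ref{choice}), this gives
\begin{equation}\label{step1}
E(u,r,y)\ll M^\epsilon\,\delta(u,r)^{1-1/2m}\,u^{\sigma/2m}\,y^{1/2}\,\|G\|_{2m}.
\end{equation}

\noindent\textbf{Step 2: Passing to the square function.} We claim that
\begin{equation}\label{step2}
\|G\|_{2m}\ll M^\epsilon\|S\|_{2m}.
\end{equation}
Expand $\E|G|^{2m}$ as a sum over $(q_1,\dots,q_{2m})$. A term vanishes if some prime power divides exactly one of the $q_j$. For any other tuple and any $K\subseteq[1,2m]$ with $|K|\geq2$, let $d_K$ be the product of one factor $p$ for each prime power $p^i$ such that $\{j:p^i\mid q_j\}=K$. Then $q_j=\prod_{K\ni j}d_K$. Therefore
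\[ \E|G|^{2m}\leq\E\sum_{(d_K)}\ \prod_{j=1}^{2m}\big|G_{\prod_{K\ni j}d_K}\big|. \]
Each variable $d_K$ occurs in at least two factors. We sum over these variables one at a time, applying Cauchy--Schwarz to two of the factors and the inequality $\|\cdot\|_{\ell^\infty}\leq\|\cdot\|_{\ell^2}$ to the others that involve the variable. This bounds the inner sum by
\[ \prod_{j=1}^{2m}\Big(\sum_{(d_K)_{K\ni j}}\big|G_{\prod_{K\ni j}d_K}\big|^2\Big)^{1/2}. \]
By the divisor bound, each of these factors is $O(M^\epsilon S)$, which proves (\ref{step2}).

\noindent\textbf{Step 3: Returning to subprogressions.} We claim that
\begin{equation}\label{step3}
\|S\|_{2m}^2\ll M^\epsilon B\,\Psi(u)\,y.
\end{equation}
For $0\leq j<m$ we have
\[ \E\,S^{2j+2}=\sum_{q_1,\dots,q_j}\E\big(|G_{q_1}\cdots G_{q_j}|^2S^2\big). \]
Fix $q_1,\dots,q_j$, put $n=q_1\cdots q_j\leq M$, and condition on the residue $r'$ of $x$ modulo a large power of $n$. This determines $G_{q_1},\dots,G_{q_j}$. By induction on $j$, it suffices to show that the conditional mean of $S^2$ is $O(M^\epsilon B\Psi(u)y)$.

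Factor each denominator $q$ as $vq'$, where every prime factor of $v$ divides $n$ and $(q',n)=1$. The number of possible $v$ is at most
\[ M^\epsilon\prod_{p\mid n}(1-p^{-\epsilon})^{-1}\ll M^{2\epsilon}. \]
The Ramanujan sum satisfies $c_v(h)=\sum_{d\mid(v,h)}\mu(v/d)d$. So on our residue class,
\[ G_{vq'}(x)=\sum_{\xi}e(x\xi)\sum_{d\mid v}\mu(v/d)\,\widehat g_{ud,r_d}(\xi), \]
where $\xi$ runs over the fractions with denominator $q'$, and $r_d$ is congruent to $r$ modulo $u$ and to $r'$ modulo $d$. The residue of $x$ modulo $q'$ is still uniformly distributed, and each $\xi$ that occurs lies in $\mathcal Q(ud,y/\Psi(v))$. Hence, for fixed $v$, orthogonality and Cauchy--Schwarz bound the conditional mean of $\sum_{q'}|G_{vq'}|^2$ by
\[ O(M^\epsilon)\sum_{d\mid v}E\big(ud,r_d,y/\Psi(v)\big). \]
Since $\Psi(ud)y/\Psi(v)\leq\Psi(u)y$, each triple here satisfies (\ref{range}), and (\ref{B}) bounds each term by $B\Psi(u)y$. Summing over $d$ and $v$ proves (\ref{step3}).

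\noindent\textbf{Step 4: Closing the inequality.} Together, (\ref{step1}), (\ref{step2}) and (\ref{step3}) give
\begin{equation}\label{step4}
E(u,r,y)\ll M^\epsilon\,\delta(u,r)^{1-1/2m}\,u^{\sigma/2m}\,\big(B\Psi(u)\big)^{1/2}\,y.
\end{equation}
By (\ref{mass}) and the inequality $u^\sigma\leq t(u)^\theta$, we have
\[ \delta(u,r)^{1-1/2m}u^{\sigma/2m}\leq2t(u)^\theta\leq2\Psi(u)^{1/2}. \]
So $E(u,r,y)\ll M^\epsilon B^{1/2}\Psi(u)y$ for every triple satisfying (\ref{range}). By the minimality of $B$ we get $B\ll M^\epsilon B^{1/2}$, and hence $B\ll M^{2\epsilon}$.

Finally, we insert this bound in (\ref{step4}) and average over $r$. The integer $m\geq\ell$ does not depend on $r$, and the average of $\delta(u,r)$ is at most $2$. The lemma follows by concavity.\qed

\subsection{Proof of Lemma \ref{level}}
Let $1\leq V\leq N/2$ and $M=N/2V$. Gallagher's lemma \cite[Lemma 1]{Gallagher} gives, for any $\xi$,
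\[ N\int_{|\beta|\leq V/N}|\widehat f(\xi+\beta)|^2\,d\beta\ll\frac1N\int_{-M}^N\Big|\frac1M\sum_{z<x\leq z+M}f(x)e(-x\xi)\Big|^2dz. \]
For each $z$, the function $(2V)^{-\sigma}f1_{(z,z+M]}$ is $M$-spread. So if (\ref{range}) holds, Lemma \ref{discrete} yields
\begin{equation}\label{arcs}
\mathcal E\big(\{b/u+\xi+\beta:\ b\in\Z,\ \xi\in\mathcal Q(u,y),\ |\beta|\leq V/N\}\big)\ll N^\epsilon V^{2\sigma}u^{\sigma/2\ell}\Psi(u)^{1/2}y.
\end{equation}

For (ii), take $\Psi(q)=t(q)^{k\rho}$, $u=s^k$ and $y=T^{k\rho}$, and note that $k\rho=2\theta(1+1/\ell)$. Then (\ref{Psi}) holds, and (\ref{range}) is the hypothesis $(sT)^{2k\ell}\leq M$. The right side of (\ref{arcs}) is at most $N^\epsilon V^{2\sigma}(sT^2)^{\theta(1+2/\ell)}$, as required.

For (i), we may assume that $N$ is large. We may also assume that $Z\leq X^{1/4}$, since $\mathcal E(\T)\ll X^\theta$. Take $\ell=1$, so that $\rho=4\sigma$, and take $\Psi=w^{4\theta}$, which satisfies (\ref{Psi}) by (\ref{wt}). Any $\alpha$ of height at most $Z$ can be written as $a/q+\beta$, where
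\[ V/2\leq1+N|\beta|<V\quad\text{and}\quad w(q)\leq Z(V/2)^{-1/k} \]
for some power of two $V\leq2Z^k$. Apply (\ref{arcs}) with $u=1$ and $y=Z^{4\theta}(V/2)^{-4\sigma}$. This is allowed, because $M\geq N^{3/4}/4$ and so $y\leq N^\sigma\leq M^{2\sigma}$. Each $V$ contributes $O(N^\epsilon Z^{4\theta}V^{-2\sigma})$, and we sum over $V$.\qed

\section{The Cosine Polynomial: Proof of Lemma \ref{cosine}}
\subsection{The arithmetic weights}
Following \cite{FLMMR}, let $b_d$ be the multiplicative function with
\[ b_{p^j}=\frac{p\gamma_p-1}{p-1}\,\gamma_p^{\,j-1}\qquad(j\geq1), \]
and put $\nu(n)=\sum_{d\leq R}b_dc_d(n)$, where $c_d$ is the Ramanujan sum. By Proposition \ref{local} we have $0\leq b_d\leq\Gamma(d)$, so $|\nu|\leq R^2$. For $\xi\in\Q/\Z$, let $F(\xi)$ be the mean value of the periodic function $\nu(n)e(\xi n^k)$. It is real, since $\nu$ is even and $k$ is odd.

\begin{lemma}\label{complete}
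We have $F(0)=1$. If $\xi$ has denominator $q$, then $|F(\xi)|\ll q^\epsilon\Gamma(t(q))$, and $F(\xi)\geq0$ if $t(q)\leq R$.
\end{lemma}

\begin{proof}
Let $C_d(\xi)$ be the mean of $c_d(n)e(\xi n^k)$, so that $F=\sum_{d\leq R}b_dC_d$. Write $\xi=\sum_p\xi_p$, where the denominator of $\xi_p$ is a power of $p$. By the Chinese Remainder Theorem, $C_d(\xi)=\prod_pC_{p^{j_p}}(\xi_p)$ when $d=\prod_pp^{j_p}$.

Fix $p$, write $\gamma=\gamma_p$, and suppose $p^h\,\|\,t(q)$. Let $g_j$ be the mean of $e(\xi_pn^k)$ over the multiples of $p^j$, and put $g_{-1}=0$. Then $C_{p^j}(\xi_p)=g_j-g_{j-1}$, and $g_j=1$ for $j\geq h$. So $C_d(\xi)=0$ unless $d\mid t(q)$. In particular $F(0)=1$.

Suppose $h\geq1$. For $j<h$, the mean of $e(\xi_pn^k)$ over those $n$ with $p^j\,\|\,n$ is $U(p^{jk}\xi_p)$. By Proposition \ref{local}, this is zero for $j\leq h-2$. For $j=h-1$ it is a real number $U$ with $|U|\leq u_p\leq2\gamma$. Hence
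\[ |g_j|\leq p^{j-h}+p^{j+1-h}|U|\leq3\gamma^{h-j}\qquad(0\leq j<h), \]
and so $b_{p^j}|C_{p^j}(\xi_p)|\leq6\gamma^h$ for $0\leq j\leq h$. Multiplying over $p$ and summing over $d\mid t(q)$ gives the upper bound for $|F(\xi)|$.

If $t(q)\leq R$, then every divisor of $t(q)$ occurs in the sum, so $F(\xi)$ is the product over $p\mid q$ of the sums $\sum_{j\leq h}b_{p^j}C_{p^j}(\xi_p)$. The function $\sum_{j\leq h}b_{p^j}c_{p^j}(n)$ depends only on $(n,p^h)$. For $i\leq h$, the mass it gives to the multiples of $p^i$ is
\[ p^{-i}\sum_{j\leq i}b_{p^j}\varphi(p^j)=\gamma^i. \]
It follows that
\[ \sum_{j\leq h}b_{p^j}C_{p^j}(\xi_p)=\gamma^h+(\gamma^{h-1}-\gamma^h)U. \]
This is nonnegative, because $U\geq-u_p=-\gamma/(1-\gamma)$.
\end{proof}

\subsection{Proof of Lemma \ref{cosine}}
Let $\mathcal S=\mathcal S(X/Y)$ be the set provided by admissibility. Put $\phi(z)=2kz^{k-1}Y^{-k}(1-z^k/Y^k)$ for $0\leq z\leq Y$, and define
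\[ W(\alpha)=\frac1{|\mathcal S|}\sum_{m\in\mathcal S}\ \sum_{1\leq n\leq Y}\phi(n)\nu(n)\cos\big(2\pi(mn)^k\alpha\big). \]

\noindent\textbf{Proof of (i).} Summing first over $m$, we have
\[ |W(\alpha)|\ll N^\epsilon R^2\sum_{n\leq Y}\phi(n)\big(H_{X/Y}(n^k\alpha)^{-4\tau}+(X/Y)^{-\tau}\big). \]
Since $\sum_n\phi(n)\ll1$, we need only treat the first term, and only for those $n$ with $H_{X/Y}(n^k\alpha)\leq X^{1/4}$. For such an $n$, dividing the optimal approximation to $n^k\alpha$ by $n^k$ gives $\alpha=a/q+\beta$, where that approximation has denominator $q/(q,n^k)$ and error $n^k\beta$. By (\ref{dil}),
\begin{equation}\label{pull}
H_X(\alpha)\leq w(q)(1+N|\beta|)^{1/k}\leq(t(q),n)\,\frac Yn\,H_{X/Y}(n^k\alpha).
\end{equation}
The right side is at most $YX^{1/4}\leq X^{1/3}$, so $q(1+N|\beta|)\leq N^{1/3}$ by (\ref{wt}). For large $N$, at most one fraction $a/q\in\T$ has this property, since distinct fractions with denominators $q$ and $q'$ differ by at least $1/qq'$. So $q$ does not depend on $n$. Using (\ref{pull}) and $4\tau\leq1$, we bound the sum over these $n$ by
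\[ H_X(\alpha)^{-4\tau}\sum_{n\leq Y}\phi(n)\,(t(q),n)\,\frac Yn\ll H_X(\alpha)^{-4\tau}\,\frac1Y\sum_{n\leq Y}(t(q),n)\ll N^\epsilon H_X(\alpha)^{-4\tau}. \]

\noindent\textbf{Proof of (ii) and (iii).} The hypothesis of (ii) and (\ref{wt}) give $q(1+N|\beta|)\leq Z^k$. Fix $m\in\mathcal S$, and note that $(mY)^k\leq N$. Each function $c_d(n)e(m^kn^ka/q)$ has period $dq$ and is bounded by $d$. So the sum of $\nu(n)e(m^kn^ka/q)$ over $n\leq z$ equals $zF(m^ka/q)+O(R^3q)$. The function $\phi(z)e(m^kz^k\beta)$ vanishes at $0$ and $Y$, and has total variation $O((1+N|\beta|)/Y)$. Moreover,
\[ \int_0^Y\phi(z)\cos(2\pi m^kz^k\beta)\,dz=2\int_0^1(1-z)\cos\big(2\pi(mY)^k\beta z\big)\,dz=J\big((mY)^k\beta\big), \]
where $J(z)=(\sin\pi z/\pi z)^2$ as before. Since $F$ is real and $R^3Z^k/Y\leq Z^{-3}$, partial summation gives
\begin{equation}\label{major}
W(\alpha)=\frac1{|\mathcal S|}\sum_{m\in\mathcal S}F(m^ka/q)\,J\big((mY)^k\beta\big)+O(Z^{-3}).
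\end{equation}
Taking $q=1$ proves (iii).

Write $t=t(q)$. By (\ref{dil}), the denominator $q'$ of $m^ka/q$ has $t(q')=t/(t,m)$. If $t\leq R$, then every term of the sum in (\ref{major}) is nonnegative by Lemma \ref{complete}. In general, Lemma \ref{complete} and the bound $\gamma_p\geq1/p$ give $|F(m^ka/q)|\ll N^\epsilon(t,m)\Gamma(t)$. Also
\[ J\big((mY)^k\beta\big)\ll\big(1+(mY)^k|\beta|\big)^{-1/k}\leq\frac X{mY}\,(1+N|\beta|)^{-1/k}. \]
As $|\mathcal S|\gg X/Y$ and $\sum_{m\leq X}(t,m)/m\ll N^\epsilon$, this proves (ii).\qed

\appendix
\section{Exponential Sum Estimates: Proof of Proposition \ref{adm}}
We use the following consequence of \cite[Theorem 4.1 and Lemmas 2.8 and 4.3--4.5]{Vaughan}. If $(a,q)=1$ and $|\beta|\leq1/2$, then
\begin{equation}\label{vaughan}
\sum_{n\leq P}e\big((a/q+\beta)n^k\big)\ll\frac{q^\epsilon P}{w(q)(1+P^k|\beta|)^{1/k}}+q^{1/2+\epsilon}(1+P^k|\beta|)^{1/2}.
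\end{equation}
Let $\mathfrak M$ be the set of $\alpha=a/q+\beta$ with $q\leq X$ and $q|\beta|\leq X^{1-k}$. For such $\alpha$ we put $L=q(1+X^k|\beta|)$, so that $L\leq2X$.

\subsection{The exponent $\tau_k$}
Take $\mathcal S(X)=[1,X]$. On $\mathfrak M$, (\ref{vaughan}) bounds the Weyl sum by $O(X^{1+\epsilon}/H_X(\alpha)+X^{1/2+\epsilon})$, which suffices since $4\tau_k\leq1$. If $\alpha\notin\mathfrak M$, then Dirichlet's theorem gives $|\alpha-a/q|\leq q^{-2}$ with $X<q\leq X^{k-1}$. For such an approximation,
\[ \sum_{n\leq X}e(\alpha n^k)\ll X^{1+\epsilon}\big(q^{-1}+X^{-1}+qX^{-k}\big)^{\tau_k}\ll X^{1-\tau_k+\epsilon}. \]
This is Weyl's inequality \cite[Lemma 2.4]{Vaughan} for the exponent $2^{1-k}$, and \cite[Theorem 5]{Bourgain} for the exponent $1/(k(k-1))$.\qed

\subsection{Large $k$}
Let $\mathcal S(X)$ be the set of integers in $[1,X]$ with no prime factor exceeding $z=X^\eta$, where $\eta>0$ is small in terms of $k$ and $\epsilon$. Then $|\mathcal S(X)|\gg_\eta X$. Wooley \cite[Theorem 1.1]{Wooley} proved that for $\alpha\notin\mathfrak M$,
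\[ \sum_{m\in\mathcal S(X)}e(\alpha m^k)\ll X^{1-\varrho(k)+\epsilon},\qquad\text{where }\ \varrho(k)^{-1}=k(\log k+O(\log\log k)). \]
For $\alpha\in\mathfrak M$ we show that the sum is $O(X^{1+\epsilon}L^{-1/6k})$. This suffices, because $H_X(\alpha)\leq L^{1/2}$ by (\ref{wt}), and $4\varrho(k)\leq1/3k$ for large $k$. Stronger bounds of this type are known, but the standard bilinear argument is short.

Put $V=L^{1/3k}$. The terms with $m\leq V$ are negligible. If $m>V$, multiply the prime factors of $m$ in decreasing order until the product $v$ first exceeds $V$, and let $p$ be the last prime used. This writes $m$ uniquely as $uv$, where $u$ has no prime factor exceeding $p$, and $v$ lies in a set $\mathcal B_p\subseteq(V,Vz]$ that does not depend on $u$. By Cauchy--Schwarz in $u$, the square of the contribution of each $p\leq z$ is at most
\[ \frac XV\sum_{v,v'\in\mathcal B_p}\Big|\sum_{u\leq P}e(\alpha\Delta u^k)\Big|,\qquad\text{where }\ P=\frac X{\max\{v,v'\}},\quad\Delta=v^k-v'^k. \]
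The terms with $v=v'$ contribute at most $X^2z/V$. If $v\neq v'$, then $a\Delta/q$ has reduced denominator at least $q/(Vz)^k$, and
\[ X^k/(Vz)^k\leq P^k|\Delta|\leq X^k. \]
So (\ref{vaughan}) and (\ref{wt}) bound the inner sum by
\[ \ll X^\epsilon\Big(\frac XV(Vz)^2L^{-1/k}+X^{1/2}\Big)\ll X^{1+\epsilon}z^2V^{-2}. \]
These terms therefore contribute $O(X^{2+\epsilon}z^4/V)$. Taking square roots and summing over $p$ gives the bound $O(X^{1+\epsilon}z^3L^{-1/6k})$, and the claim follows on taking $\eta\leq\epsilon$.\qed

\section{Proofs of Proposition \ref{local} and (\ref{ruzsa})}
\subsection{Proof of Proposition \ref{local}}
Suppose $p^s\,\|\,k$. As $k$ is odd, every integer congruent to $1$ modulo $p^{s+1}$ is a $k$th power modulo $p^e$. If $e\geq s+2$, the group of $k$th powers of units modulo $p^e$ is therefore invariant under adding $p^{e-1}$, and so $U(\xi)=0$. This covers all $e>k$, and all $e\geq2$ when $p\nmid k$.

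The average of $U(a/p)$ over $1\leq a<p$ is $-1/(p-1)$. Hence $1/(p-1)\leq u_p\leq1$, that is, $1/p\leq\gamma_p\leq1/2$. If $p\mid k$, the other two upper bounds follow from $\gamma_p\leq1/2$. If $p\nmid k$, the bound for Gauss sums and the inequality of arithmetic and geometric means give
\[ u_p\leq\frac{1+(k-1)\sqrt p}{p-1}\leq\frac1{p-1}\sum_{i=0}^{k-1}p^{i/k}=\frac1{p^{1/k}-1}. \]
The first of these inequalities implies $\gamma_p\leq kp^{-1/2}$, and the whole chain implies $\gamma_p\leq p^{-1/k}$.

For the last assertion, fix $0<\epsilon<1$ and let $k$ be large. If $p\leq k^{1+\epsilon}$, then
\[ \frac{\log(1/\gamma_p)}{\log p}\geq\frac{\log2}{(1+\epsilon)\log k}. \]
If $p>k^{1+\epsilon}$, then the $k$th powers form a subgroup of $\mathbb F_p^\times$ of order at least $p^{\epsilon/3}$. By the theorem of Bourgain, Glibichuk, and Konyagin \cite{BGK}, there is $\delta=\delta(\epsilon)>0$ such that, for large $p$, every nontrivial additive character has average at most $p^{-\delta}$ in absolute value on such a subgroup. So $\gamma_p\leq u_p\leq p^{-\delta}$. Thus $\lambda_k\geq\log2/((1+\epsilon)\log k)$ for all large $k$.\qed

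\subsection{Proof of (\ref{ruzsa})}
We recall Ruzsa's construction. Let $p=2k+1$, so that the nonzero $k$th powers modulo $p$ are $\pm1$. Consider the integers in $[0,p^{kj})$ whose base $p$ digits, in the positions divisible by $k$, belong to $\{0,2,\dots,2k-2\}$. If two of them differed by a nonzero $k$th power, their lowest differing digits would be in such a position and would differ by $\pm1$ modulo $p$, which is impossible. Hence $D_k(p^{kj})\geq(k/p)^jp^{kj}$ for every $j$, and (\ref{ruzsa}) follows.\qed

\begin{thebibliography}{99}

\bibitem{Adajar}
{\sc C. F. E. Adajar, R. Agrawal, M. R. Choudhuri, C. Y. Chuah, S. Fan, S. Hegde, A. Lott, K. Nandakumar, N. R. Ponagandla}, {\em Extensions of the Furstenberg--S\'ark\"ozy theorem via the arithmetic level-$d$ inequality}, arXiv:2605.16216.

\bibitem{BakerBook}
{\sc R. C. Baker}, {\em Diophantine inequalities}, Oxford University Press, 1986.

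\bibitem{Baker}
{\sc R. C. Baker}, {\em Small fractional parts of polynomials}, Funct. Approx. Comment. Math. 55 (2016), pp. 131--137.

\bibitem{BPPS}
{\sc A. Balog, J. Pelik\'an, J. Pintz, E. Szemer\'edi}, {\em Difference sets without $k$-th powers}, Acta Math. Hungar. 65 (1994), pp. 165--187.

\bibitem{BM}
{\sc T. F. Bloom, J. Maynard}, {\em A new upper bound for sets with no square differences}, Compos. Math. 158 (2022), pp. 1777--1798.

\bibitem{Bourgain}
{\sc J. Bourgain}, {\em On the Vinogradov mean value}, Proc. Steklov Inst. Math. 296 (2017), pp. 30--40.

\bibitem{BGK}
{\sc J. Bourgain, A. A. Glibichuk, S. V. Konyagin}, {\em Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. London Math. Soc. 73 (2006), pp. 380--398.

\bibitem{FLMMR}
{\sc S. Fan, A. Lott, \'A. Magyar, M. Matolcsi, I. Z. Ruzsa}, {\em On the van der Corput property for cubes}, arXiv:2611.05267.

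\bibitem{Furst}
{\sc H. Furstenberg}, {\em Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. d'Analyse Math. 31 (1977), pp. 204--256.

\bibitem{Gallagher}
{\sc P. X. Gallagher}, {\em A large sieve density estimate near $\sigma=1$}, Invent. Math. 11 (1970), pp. 329--339.

\bibitem{GS}
{\sc B. Green, M. Sawhney}, {\em New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.

\bibitem{HLR}
{\sc M. Hamel, N. Lyall, A. Rice}, {\em Improved bounds on S\'ark\"ozy's theorem for quadratic polynomials}, Int. Math. Res. Not. (2013), pp. 1761--1782.

\bibitem{KLLM}
{\sc P. Keevash, N. Lifshitz, E. Long, D. Minzer}, {\em Hypercontractivity for global functions and sharp thresholds}, J. Amer. Math. Soc. 37 (2024), pp. 245--279.

\bibitem{Krachun}
{\sc D. Krachun}, {\em Square-difference-free sets beyond the three-quarter barrier}, arXiv:2608.01325.

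\bibitem{Lau}
{\sc C. F. Lau}, {\em Simultaneously small fractional parts of polynomials}, preprint (2024).

\bibitem{Lewko}
{\sc M. Lewko}, {\em An improved lower bound related to the Furstenberg--S\'ark\"ozy theorem}, Electron. J. Combin. 22 (2015), P1.32.

\bibitem{LMP}
{\sc A. Lott, \'A. Magyar, N. R. Ponagandla}, {\em Power-saving density bounds for $K$-point configurations in $\Z^d$}, arXiv:2609.13126.

\bibitem{MR}
{\sc M. Matolcsi, I. Z. Ruzsa}, {\em Difference sets and positive exponential sums II: cubic residues}, Proc. Steklov Inst. Math. 314 (2021), pp. 138--143.

\bibitem{Maynard}
{\sc J. Maynard}, {\em Simultaneous small fractional parts of polynomials}, Geom. Funct. Anal. 31 (2021), pp. 150--179.

\bibitem{OAI1}
{\sc OpenAI}, {\em A power saving for square-difference-free sets}, preprint (2026).

\bibitem{OAI2}
{\sc OpenAI}, {\em A power saving for intersective polynomial differences with an exponent depending only on the degree}, preprint (2026).

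\bibitem{PSS}
{\sc J. Pintz, W. L. Steiger, E. Szemer\'edi}, {\em On sets of natural numbers whose difference set contains no squares}, J. London Math. Soc. 37 (1988), pp. 219--231.

\bibitem{Ruzsa}
{\sc I. Z. Ruzsa}, {\em Difference sets without squares}, Period. Math. Hungar. 15 (1984), pp. 205--209.

\bibitem{Sark}
{\sc A. S\'ark\"ozy}, {\em On difference sets of sequences of integers I}, Acta Math. Hungar. 31 (1978), pp. 125--149.

\bibitem{Vaughan}
{\sc R. C. Vaughan}, {\em The Hardy--Littlewood method}, second edition, Cambridge University Press, 1997.

\bibitem{Wooley}
{\sc T. D. Wooley}, {\em New estimates for smooth Weyl sums}, J. London Math. Soc. 51 (1995), pp. 1--13.

\end{thebibliography}
\end{document}
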